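\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ee}{\mathcal E}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The geometry of helicoids of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Hoffman, Traizet and White constructed, for every $g$, an embedded minimal surface of genus $g$ that is asymptotic to a fixed helicoid. We prove that as $g\to\infty$ these surfaces converge to the union of a horizontal plane and a different helicoid, namely the original one rotated through a right angle. The handles collapse onto the line of intersection, and after rescaling they converge to singly periodic Scherk surfaces.
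\end{abstract}
\keywords{complete embedded minimal surface, helicoid, Scherk surface}
\subjclass[2020]{Primary: 53A10; Secondary: 49Q05}
\maketitle

\section{Introduction and Statement of Results}

Let $X$, $Y$ and $Z$ be the coordinate axes of $\RR^3$, let $P$ be the plane $z=0$, and let
\[
H=\{y\cos z=x\sin z\},\qquad \hat H=\{x\cos z=-y\sin z\}.
\]
The helicoid $H$ contains $X\cup Z$. Rotating it about $Z$ through $\pi/2$ gives $\hat H$, which meets $P$ along $Y$. By a {\em $Y$-helicoid} of genus $g\ge1$ we mean a properly embedded minimal surface $M$ of genus $g$ with one end such that
\begin{equation}\label{class}
\begin{aligned}
&\text{$M$ is asymptotic to $H$,}\\
&\text{$M\cap H=X\cup Z$, and}\\
&\text{$M\cap Y$ consists of $2g+1$ points.}
\end{aligned}
\end{equation}
The first condition means that, outside a compact set, $M$ is the normal graph over $H$ of a function that tends to zero together with its gradient.

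Weber, Hoffman and Wolf \cite{WHW} and Hoffman and White \cite{HW1} constructed embedded genus-one helicoids containing $X\cup Z$. Hoffman and White \cite{HW2} proved that every such surface satisfies \eqref{class}, and Ji, Liu, Xie and Yang \cite{JLXY} recently showed that there is only one. Hoffman, Traizet and White \cite[Theorem 3]{HTW} proved that $Y$-helicoids exist for every genus. Their proof uses degree theory and two passages to the limit, and it says little about the shape of the surfaces. For $g>1$ that shape has been known mainly from computer pictures, such as those of Schmies \cite{Sch}.

In this paper we determine the shape when the genus is large.

\begin{theorem}\label{main}
Let $M_n$ be any sequence of $Y$-helicoids whose genera tend to infinity.
\begin{enumerate}[\upshape 1.]
\item The $M_n$ converge to $\hat H\cup P$, smoothly and with multiplicity one on compact subsets of $\RR^3\setminus Y$.
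\item For each $p=(0,y,0)$ there are $d_n\to0$ such that a subsequence of $(M_n-p)/d_n$ converges smoothly to a singly periodic Scherk surface. Its wings are parallel to $P$ and to the tangent plane of $\hat H$ at $p$, which meet at the angle $\arctan(1/|y|)$.
\end{enumerate}
\end{theorem}

Thus each $M_n$ is asymptotic to $H$, but the limit is not: the helicoid turns through a right angle and a plane splits off. In particular, embedded genus-$g$ helicoids of fixed pitch satisfy no curvature bound independent of $g$. We do not settle whether there is only one $Y$-helicoid of each genus. Theorem~\ref{main} shows that any two of large genus are close to each other on any given compact set. The proof gives no rate of convergence.

Section~\ref{structure} gives a description of $Y$-helicoids that is independent of the genus. Far from $Z$, all the handles join the same two nearly horizontal sheets. In Section~\ref{flat} we show that handles between two such sheets contribute with a definite sign to the first variation under horizontal dilation, whatever their number and sizes. In Section~\ref{cross} we prove:

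{\em Where a $Y$-helicoid is close to two planes crossing along $Y$, the scale of its handles is comparable at all points of $Y$. The constants are independent of the angle between the planes.}

This is Proposition~\ref{harnack}. In Section~\ref{far} we use these results to prove:

{\em Either all the handles stay in a fixed ball, or the handles collapse along a ray of $Y$.}

This is Theorem~\ref{dichotomy}. The reason is that each distant handle is pulled toward the axis, and the accumulated pressure crushes the inner ones. In Section~\ref{limit} we show that collapse spreads along all of $Y$, and we identify the limit.

Balancing of forces between catenoidal necks goes back to Traizet \cite{Tr}. It is used in \cite{HTW} to keep a bounded number of handles from drifting to infinity. Here the number is unbounded, and we cannot assume that the handles are separated. That balancing should govern the size of Scherk handles along a curve is familiar from the constructions of Kapouleas \cite{Ka}. The blow-up argument of Section~\ref{cross} is in the spirit of Simon \cite{Si}, and Lemma~\ref{flatlimit} is analogous to Delort's theorem on vortex sheets \cite{De}. We use Bi's recent classification \cite{Bi} of minimal surfaces of density two.

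We write $A\lesssim B$ for $A\le CB$. Constants $c,C>0$ and terms $o(1)$ never depend on the surface or on its genus. We write $\xi=\sqrt{x^2+z^2}$ for the distance to $Y$ and $(n_x,n_y,n_z)$ for the unit normal. The {\em area ratio} of a surface in a ball of radius $r$ is its area there divided by $\pi r^2$.

\section{Structural properties of $Y$-helicoids}\label{structure}

Let $M$ be a $Y$-helicoid. By Schwarz reflection it is invariant under the rotations $\rho_X$, $\rho_Y$, $\rho_Z$ through $\pi$ about the axes. We call the points of $M\cap Y$ {\em nodes}. They are the fixed points of $\rho_Y$, and $M$ is perpendicular to $Y$ at each of them. By the Riemann--Hurwitz formula, $M/\rho_Y$ is homeomorphic to a plane.

\subsection*{The surface away from the nodes}

\begin{lemma}\label{disks}
If $U$ is a convex $\rho_Y$-invariant open set, then each component of $(M\cap U)/\rho_Y$ is simply connected. In particular, the components of $M\cap U$ without nodes are disks. If $r\le \xi(q)/10$, then each component of $M\cap\BB(q,r)$ is a disk.
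\end{lemma}

\begin{proof}
A Jordan curve in $M/\rho_Y$ bounds a disk. The preimage of that disk is a compact minimal surface, so it lies in the convex hull of its boundary. In the last case the boundary lies in $\BB(q,r)\cup\rho_Y\BB(q,r)$. By comparison with catenoids, no connected minimal surface spans these two balls, so the preimage lies in their union.
\end{proof}

We use two curvature estimates for embedded minimal disks. One holds under an area bound \cite{SS}. The other, the one-sided estimate \cite[Theorem 0.2]{CM}, holds for disks that lie on one side of a plane and come close to it. By Lemma~\ref{disks}, they give the following for any union $N$ of components of $M\cap\BB(q,r)$ that contains no node.
\begin{enumerate}[\upshape (a)]
\item If the area ratio of $N$ is bounded, then the second fundamental form of $N$ is $O(1/r)$ in $\BB(q,r/2)$.
\item If $N$ lies within distance $h\le cr$ of a plane through $q$, then $N\cap\BB(q,r/2)$ consists of graphs over that plane, with $|\nabla^ku|\lesssim h/r^k$.
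\end{enumerate}

Let $(r,\theta,z)$ be cylindrical coordinates and let $F=\theta-z$. The component $H^+$ of $\RR^3\setminus H$ that contains the positive $y$-axis is given by $0<F<\pi$, where now $\theta$ ranges over $\RR$. Let
\[
D=M\cap H^+,\qquad N_0=D\cap\{0<\theta<\pi\}.
\]

\begin{proposition}\label{sheets}
There are constants $R_0$ and $K$ with the following property. The part of $D$ in $\{r\ge R_0\}$ and outside the strip $\{0<\theta<\pi,\ |x|\le K\}$ consists of the graph of a function $u^+$, defined for $\theta>0$, and the graph of $u^-(r,\theta)=-u^+(r,\pi-\theta)$. Moreover $u^+(r,0)=0$, $u^+>u^-$ where both are defined, and
\[
|\nabla^k u^\pm|\lesssim \big(r\min(1,|\theta-\pi/2|)\big)^{-k}.
\]
\end{proposition}

\begin{proof}
Since $M\cap H=X\cup Z$, each component of $M$ over a disk missing $Z$ lies in a slab of bounded height. So (b) shows that the stated part of $D$ is a union of graphs satisfying the estimates. Their number is constant over each of the four regions cut out by the rays $\theta=0$, $\theta=\pi$ and the strip. We may therefore count them as $r\to\infty$.

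There $M$ has one sheet near $F=0$ and one near $F=\pi$. The first contains the positive $x$-axis. By the symmetry $\rho_X$, it lies in $H^+$ either exactly for $\theta>0$ or exactly for $\theta<0$. The second sheet is its image under $\rho_Y$. In the case $\theta<0$, the surface $N_0$ would be bounded. That is impossible, since $N_0$ contains a node and its boundary lies in the plane $y=0$. The order of the sheets at infinity persists by embeddedness.
\end{proof}

\begin{lemma}\label{slices}
The harmonic function $y$ has no critical points on $N_0/\rho_Y$.
\end{lemma}

\begin{proof}
Its level sets contain no loops, because $M/\rho_Y$ is a plane. A critical level set would thus have at least four ends. By Proposition~\ref{sheets}, each level set has four ends in $N_0$, and so only two in the quotient.
\end{proof}

\subsection*{Area bounds and limits}

On any minimal surface,
\begin{equation}\label{barrier}
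\Delta\big(\xi^2-\tfrac12(y-y_0)^2\big)\ge1,\qquad \Delta\big(r^2-\tfrac12(z-z_0)^2\big)\ge1 .
\end{equation}
Hence $f=(\xi^2+b^2-\frac12(y-y_0)^2)_+$ satisfies $\Delta f^2\ge 2f$. Integrating against a cutoff function of $\xi$ gives
\begin{equation}\label{tube}
\operatorname{area}\{\xi\le b,\ |y-y_0|\le b\}\lesssim\operatorname{area}\{b\le\xi\le 2b,\ |y-y_0|\le4b\}.
\end{equation}

By Proposition~\ref{sheets} and \eqref{tube}, for each large $R$ the part of $M$ in $\{R\le r\le2R\}$ has bounded area per unit height. Apply the first variation formula to $e^{-|z|/4R}(x,y,0)$, cut off in that region. It follows that the areas of $Y$-helicoids are locally bounded, independently of the genus.

So every sequence has a subsequence that converges as varifolds, and by (a) the convergence is smooth away from $Y$. The same holds for dilations about points of $Y$. A cone with vertex on $Y$ that arises in this way is $\rho_Y$-invariant, and its support is smooth and embedded away from $Y$. Therefore
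\begin{equation}\label{cones}
\begin{gathered}
\text{such a cone is either a union of half-planes bounded by $Y$}\\
\text{or a multiple of a plane perpendicular to $Y$.}
\end{gathered}
\end{equation}

A nonplanar properly embedded minimal surface has density at least two at infinity. By the usual blow-up argument,
\begin{equation}\label{gap}
\begin{gathered}
\text{an area ratio at most $2-\eps$ in $\BB(q,r)$ gives}\\
\text{a curvature bound $C_\eps/r$ in $\BB(q,r/C_\eps)$.}
\end{gathered}
\end{equation}
Bi \cite[Theorem 1.1]{Bi} proved:

{\em A connected, properly embedded minimal surface in $\RR^3$ with density two at infinity is a catenoid or a singly periodic Scherk surface.}

Consider a limit, in all of $\RR^3$, of dilated $\rho_Y$-invariant pieces of $Y$-helicoids with area ratios at most $2+o(1)$. If it has a point of density two, it is a cone. Otherwise the convergence is smooth, by \eqref{gap}. Thus
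\begin{equation}\label{list}
\text{such a limit is a plane, two planes, a catenoid, or a Scherk surface.}
\end{equation}
The two planes may coincide.

\section{Minimal surfaces with two nearly horizontal sheets}\label{flat}

Let $D_R$ be the disk of radius $R$ about the origin in $P$. A {\em flat piece of radius $R$} is a $\rho_Y$-invariant portion $N$ of a $Y$-helicoid, moved by a similarity that preserves $Y$, with the following properties: it lies in $D_{2R}\times[-\pi,\pi]$, its boundary lies over $\partial D_{2R}$, and it consists of two graphs $u^+>u^-$ over $\{|x|>K\}$. Throughout this section $R\to\infty$.

By \eqref{tube} and monotonicity, the area ratios of $N$ are at most $2+o(1)$. Since $z$ is bounded and harmonic, $\int|\nabla z|^2\lesssim1$ over $D_{3R/2}$.

Let $\Pi$ be the projection to $P$, and define measures
\[
T=\Pi_*\big((1+n_z^2)\,dA\big)-4\,dx\,dy,\qquad Q=\Pi_*\big((n_x-in_y)^2\,dA\big).
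\]
For a horizontal vector field, written as a compactly supported complex function $U$ of $x+iy$, the first variation formula reads
\begin{equation}\label{TQ}
\int\partial U\,dT=\int\db U\,dQ .
\end{equation}
Where $N$ consists of two graphs of small slope, $T$ has density comparable to $\sum|\nabla u^\pm|^4$. Up to an error of that size, $Q$ has density $\sum(u^\pm_x-iu^\pm_y)^2$. For a catenoid with vertical axis and neck radius $\lambda$, the divergence theorem gives $\int dT=-2\pi\lambda^2$, and $\int d|T|=C\lambda^2$.

Also, $\int_N z\,\Delta_N\psi=0$ for compactly supported $\psi(x,y)$, so
\begin{equation}\label{mean}
\Big|\int_N z\,(\psi_{xx}+\psi_{yy})\Big|\lesssim\int_N|D^2\psi|\,|z|\,|\nabla z|^2 .
\end{equation}

Let $\Ee$ be the projection of the measure $|\nabla z|^2dA$, restricted to the set where $|\nabla z|\ge A/R$. Here $A$ is a large constant.

\begin{proposition}\label{sign}
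To each flat piece we can associate a number $\Lambda\ge0$ such that:
\begin{enumerate}[\upshape 1.]
\item $\Lambda\log R\lesssim \Ee(D_{3R/2})+R^{-c}\lesssim 1$.
\item $|T|(D_{R/2})\lesssim\Lambda+R^{-c}$. If $\psi\ge0$ is supported in $D_{R/2}$ and $\psi+R|\nabla\psi|\le1$, then
\[
\int\psi\,dT\le-c\int\psi\,d|T|+o(\Lambda)+CR^{-c}.
\]
\item $\Ee(D_{R/4})\lesssim|T|(D_{R/2})\log R+\Lambda+R^{-c}$.
\item Within horizontal distance $R^{1/8}$ of a node in $D_{R/2}$, we have $|z|\lesssim\sqrt\Lambda\,\log R$.
\end{enumerate}
\end{proposition}

\begin{proof}
The measure $\mu=\Delta_N|z|$ is nonnegative. It is twice the vertical flux through $\{z=0\}$. Divide $Y\cap D_R$ into consecutive intervals $I_j$ of length $\ell=R^{1/4}$. Let $\mu_j$ be the mass of $\mu$ within distance $10\ell$ of $I_j$, and put
\[
\lambda_j=R^{-1}+\sum_k2^{-|j-k|}\mu_k,\qquad\Lambda=\sum_j\lambda_j^2 .
\]

For $p\in Y$ and $\ell\le b\le\sqrt R$, a cutoff function and the Schwarz inequality give
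\[
\mu(\BB(p,b))^2\lesssim\Big(\frac1b\int_{\BB(p,2b)}|\nabla z|\Big)^2\lesssim\int_{\BB(p,2b)}\Big(\frac{1+|x|}b\Big)^{1/2}|\nabla z|^2 .
\]
Sum over points $p$ spaced $b/2$ apart. When $b\ge100\ell$, the sum of the left sides dominates $c\sum\mu_j^2$. Now sum over the $c\log R$ dyadic values of $b$. The weights on the right have a bounded sum. Points with $|\nabla z|<A/R$ contribute $O(R^{-1/2})$. This proves statement~1.

\begin{claim}
Let $p\in I_j$ be a node, and write $\lambda=\lambda_j$. Within horizontal distance $b\le2R^{1/8}$ of $p$,
\begin{equation}\label{jensen}
|z|\lesssim\lambda\log(2+b/\lambda).
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim]
Fix a small $\eps$. Let $b_0$ be the least radius at which the area ratio about $p$ is $2-\eps$; it is bounded, since there are two sheets. The tangent plane at $p$ is vertical, so \eqref{gap} shows that the flux near $p$ is at least $cb_0$. Thus $b_0\lesssim\lambda$.

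Take $p$ as origin. Let $\chi$ be a radial bump function with integral one over $P$, supported in the unit ball and constant on the ball of radius $1/2$. Put $\chi_k(q)=4^{-k}\chi(2^{-k}q)$ and $a_k=\int_N\chi_k|z|$. By the mean value inequality, $|z|\lesssim a_{k+2}$ in $\BB(p,2^k)$. There is a bounded radial function $G_k$, supported in $\BB(p,2^{k+1})$, whose planar Laplacian is $\chi_{k+1}-\chi_k$. On $N$,
\[
\Delta_NG_k=\chi_{k+1}-\chi_k+O(|q^\perp|^2/|q|^4),
\]
and the error is supported where $|q|$ is comparable to $2^k$. Pairing with $|z|$ gives
\[
a_{k+1}\le a_k+C\lambda+C\eps_k\,a_{k+3}.
\]
By the monotonicity formula, the sum of the $\eps_k$ over $2b_0\le2^k\le\ell$ is $O(\eps)$. Start at a scale comparable to $\lambda$, where $a_k\lesssim\lambda$, and let $A_k$ be the running maximum of the $a_k$. Then
\[
A_k\le C\lambda\log(2+2^k/\lambda)+C\eps A_{k+3}.
\]
Iterate this up to the scale $\ell$, where $A_k\lesssim1$. If $2^k\lesssim R^{1/8}$ and $\eps$ is small, the remainder is at most $1/R$. This proves \eqref{jensen} in balls. For $b\ge2\pi$ balls and vertical cylinders are interchangeable. The same then follows at smaller scales by downward induction.
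\end{proof}

Statement~4 follows from the claim.

For a point $q$, let $b(q)$ be the horizontal distance to the nearest node. If $b(q)\le R^{1/8}$ and that node is in $I_j$, we say that $q$ {\em belongs to} $I_j$. At points with $b>R^{1/8}$ the slope is $O(R^{-1/8})$ by (b), so these points contribute $O(R^{-1/4})$ to $|T|$. Integrating $\Delta_N(h-|z|)_+^2$ against a cutoff function at scale $\ell$ gives
\begin{equation}\label{low}
\int_{\{|z|\le h\}}|\nabla z|^2\lesssim h\lambda_j+h^2
\end{equation}
over the points within distance $\ell$ of $I_j$.

Consider the points belonging to $I_j$ with $b$ comparable to $2^k\lambda_j$, for $k$ large. By \eqref{jensen}, (b) and \eqref{low}, they have height $O(k\lambda_j)$, slope $O(k2^{-k})$, and total energy $O(k^2\lambda_j^2)$. So their contribution to $|T|$ is $O(k^44^{-k}\lambda_j^2)$. Given $\eps$, we can therefore choose $L$ so that the points with $b\ge L\lambda_j$ contribute at most $\eps\Lambda$.

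Cover the remaining points by balls $\BB(p,2L\lambda_j)$ centered at nodes, with bounded overlap. By \eqref{list} and \eqref{jensen}, every limit of the surfaces $(N-p)/\lambda_j$ is either a catenoid with vertical axis and bounded neck, or the plane $P$ with multiplicity two. (Multiplicity one is excluded because the tangent plane at $p$ is vertical.) Fix $\eps'$ much smaller than $\eps$. For large $R$, each ball is then of one of two kinds.

For the first kind, $|z|\le\eps'\lambda_j$ in the doubled ball. By Almgren's Lipschitz approximation theorem \cite[5.4]{Br}, $N$ is a two-valued Lipschitz graph there, except over a set whose measure, and the area of $N$ above it, are $O(\int|\nabla z|^2)$. So the mass of $T$ in the ball is $O(\int|\nabla z|^2)$. By \eqref{low}, these balls contribute $O(\eps'\Lambda)$ in all.

For the second kind, $N$ is smoothly close, in an arbitrarily large multiple of the ball, to a catenoid whose neck radius is comparable to $\lambda_j$. Two of these catenoidal regions either describe the same neck or can be taken disjoint. On each of them $\int dT\le-c\int d|T|$. The neck radii of those belonging to $I_j$ have sum $O(\lambda_j)$, because each neck carries its own flux. Statement~2 follows.

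For statement~3, the points with $b\le L\lambda_j$ have total energy $O(\Lambda)$, where $L$ is now fixed. At any other point $q\in D_{R/4}$, the surface consists of two graphs of small slope over the disk of radius $b(q)/2$. Apply \eqref{TQ} and \eqref{mean} to the Cauchy kernel with pole $q$, smoothed at scale $\min(b(q),R)/10$ and cut off at scale $R/8$. Put $f_\pm=u^\pm_x-iu^\pm_y$. These functions are holomorphic up to errors cubic in the slope. We obtain
\begin{align*}
|f_+^2+f_-^2|(q)&\lesssim R^{-2}+\int\frac{d|T|(q')}{(b(q)+|q-q'|)^2},\\
|f_++f_-|(q)&\lesssim R^{-1}+\int_N\frac{|z|\,|\nabla z|^2}{(b(q)+|q-q'|)^3}+\text{(cubic error)}.
\end{align*}
Since $b\ge1/R$, the first integral has $L^1$ norm $O(|T|(D_{R/2})\log R)$. The square of the cubic error has integral $O(|T|(D_{R/2}))$.

In the second integral, the points belonging to $I_j$ with $b$ comparable to $2^k\lambda_j$ have mass $O(k^3\lambda_j^3)$. So they contribute $O(k^34^{-k}\lambda_j)$ to the $L^2$ norm. Those with $b\le L\lambda_j$ contribute $O(\lambda_j)$, since adjacent $\lambda_j$ are comparable. Up to an error $O(R^{-c})$, these contributions are supported within distance $\ell$ of $I_j$. The points with $b>R^{1/8}$ contribute $O(R^{-c})$. So the square of the $L^2$ norm is $O(\Lambda+R^{-c})$.

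Finally, $|f_+|^2+|f_-|^2\lesssim|f_+^2+f_-^2|+|f_++f_-|^2$. Where $|\nabla z|\ge A/R$, the terms $R^{-2}$ can be absorbed on the left. This proves statement~3.
\end{proof}

We write
\[
m=u^++u^-,\qquad w=u^+-u^- .
\]
By the symmetry $\rho_Y$, the function $m$ is odd in $x$ and $w$ is even.

\begin{lemma}\label{flatlimit}
Take flat pieces with $R\to\infty$, and divide $x$ and $y$ by $R$. After passing to a subsequence, $m$ and $w$ converge away from $\{x=0\}$ to harmonic functions. In the limit:
\begin{enumerate}[\upshape 1.]
\item $m$ extends harmonically across $\{x=0\}$, the function $(w_x-iw_y)^2$ extends holomorphically, and the limit of $Q$ has no singular part.
\item All limit points of the surfaces lie between the two limit graphs.
\item If the limit is defined on the whole plane and $w\lesssim1+|x|+|y|$, then $w=2W+\alpha|x|$ for constants $W,\alpha\ge0$.
\end{enumerate}
\end{lemma}

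\begin{proof}
The assertion about $m$ follows from \eqref{mean}. By Proposition~\ref{sign} the mass of $T$ tends to zero, so by \eqref{TQ} the limit of $Q$ is a holomorphic function. It equals $\frac12(m_x-im_y)^2+\frac12(w_x-iw_y)^2$. In particular $w$ is Lipschitz.

Statement~2 follows from the maximum principle in a thin strip, applied to $\pm z$ plus a multiple of the first function in \eqref{barrier}.

In statement~3, the entire function $(w_x-iw_y)^2$ is $O((1+x^2+y^2)/x^2)$, so it is constant. Since $w\ge0$, the formula follows.
\end{proof}

\section{Minimal surfaces close to two crossing sheets}\label{cross}

A {\em cross} is a pair of distinct planes containing $Y$. Let $a\in(0,\pi/2]$ be the angle between them. In this section $N$ is a $\rho_Y$-invariant union of components of a $Y$-helicoid in a ball centered on $Y$, moved by a similarity that preserves $Y$.

\begin{definition}
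We say that $N$ is {\em $\eta$-crossed} in $\BB(p,r)$, $p\in Y$, if there it lies within distance $\eta ar$ of a cross of angle $a$, and its part in $\{\xi\ge r/10\}$ consists of one graph over each of the four half-planes.
\end{definition}

By (b), these four {\em wings} extend inward as graphs to $\xi=C\eta r$. By \eqref{tube}, the area ratios are at most $2+o(1)$ as $\eta\to0$.

\subsection*{The models and their flux defect}

Consider surfaces $N_i$ with four wings and area ratios at most $2+o(1)$. Suppose that $(N_i-p_i)/\eps_i$ lies within $Ca_i$ of a cross of angle comparable to $a_i$, in balls that exhaust $\RR^3$.

If $a_i$ does not tend to zero, then by \eqref{list} a subsequence converges to a cross or to a Scherk surface. If $a_i\to0$, we make one plane of the cross horizontal and also divide $z$ by $a_i$. By Lemma~\ref{flatlimit}, the wings then subconverge to
\begin{equation}\label{flatmodel}
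z=\beta x\pm(W+\tfrac12\alpha|x|),\qquad\alpha>0 .
\end{equation}
We call any of these limits a {\em model at $p_i$ at scale $\eps_i$}, and we call $W$ the {\em offset}.

The conjugate $y^*$ of the harmonic function $y$ is single-valued on the plane $M/\rho_Y$. In the quotient there are two wings, and $y^*$ increases outward on one and decreases outward on the other. Let $q_1$ and $q_2$ be points of these two wings with the same $y$ and the same $\xi$. Consider
\begin{equation}\label{defect}
(\xi-y^*)(q_1)+(\xi+y^*)(q_2)=2\xi-\frac12\int|\nabla y|,
\end{equation}
where the integral is over the part of the level set of $y$ in $N$ within distance $\xi$ of $Y$. Take $\xi=L\eps_i$, divide by $a_i^2\eps_i$, and let first $i\to\infty$ and then $L\to\infty$. The result is the {\em defect} $\tau$ of the model.

To compute it, average \eqref{defect} over $y$, which turns the integral into $\int|\nabla y|^2dA$. For a Scherk surface, use $|\nabla y|^2=\frac12\Delta\xi^2-2n_y^2$ and the divergence theorem. This shows that $a^2\tau$ is the integral of $n_y^2$ per unit length of $Y$. For \eqref{flatmodel}, use
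\[
|\nabla y|^2=\tfrac12(1+n_z^2)+\tfrac12(n_x^2-n_y^2).
\]
In the limit $T$ vanishes and $Q$ has no singular part. So the integral over $\{|x|\le L\}$ is the same as for $W=0$. Comparing $\xi$ with $|x|$ on the wings gives $\tau=\alpha W$.

Thus $\tau\ge0$ in all cases, and $\tau=0$ only if the model is a cross.

\begin{lemma}\label{conservation}
Let $\mathcal K_i$ be one of the following:
\begin{enumerate}[\upshape (i)]
\item a cross of angle $a_i$;
\item the surface $\frac8{y_i}\big((\hat H\cup P)-(0,y_i,0)\big)$, restricted to its two sheets through $Y$, where $a_i=1/y_i\to0$.
\end{enumerate}
Suppose that in $\BB(0,4)$ the surface $N_i$ has four wings, lies within $o(a_i)$ of $\mathcal K_i$, and lies within $a_i(\eps_i+\xi/100)$ of $\mathcal K_i$, where $\eps_i\to0$.

Then, after passing to a subsequence, there is a continuous function $\tau$ on $[-1,1]$ such that every model at scale $\eps_i$ at points $p_i\to(0,y,0)$ has defect $\tau(y)$. In case {\rm (i)}, $\tau$ is constant. In case {\rm (ii)}, the offset $W(y)$ is nondecreasing.
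\end{lemma}

\begin{proof}
We omit the index $i$. Each wing is a graph $u$ over the part of a half-disk where $\xi\ge C\eps$. Let $v$ solve the minimal surface equation on the half-disk of radius $3$, with $v=0$ on $Y$ and with boundary values $u$ on the arc, cut off near its ends. On the half-disk of radius $2$, the derivatives of $v$ are $O(a)$, and they are within $o(a)$ of those of $\mathcal K$. By the maximum principle and gradient estimates,
\begin{equation}\label{uv}
|u-v|\lesssim a\eps,\qquad|\nabla(u-v)|\lesssim a\eps/\xi .
\end{equation}
In particular the models exist.

Describe a wing by its angle $\vartheta(\xi,y)$ about $Y$, and put $\mathsf p=\xi\vartheta_\xi$ and $\mathsf q=\xi\vartheta_y$. Then
\[
\pm dy^*=\frac{(1+\mathsf p^2)\,d\xi+\mathsf p\mathsf q\,dy}{\sqrt{1+\mathsf p^2+\mathsf q^2}} .
\]
Let $\Theta$ be the value of $\xi\mp y^*$ on the graph of $u$ minus its value on the graph of $v$, as a function of $(\xi,y)$. On the graph of $v$ we normalize $y^*$ to vanish on $Y$, so that $\xi\mp y^*=O(a^2\xi^3)$ there.

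For $v$ we have $\mathsf p,\mathsf q=O(a\xi)$, and these are $o(a\xi)$ if that sheet of $\mathcal K$ is a plane. By \eqref{uv}, the values for $u$ differ from these by $O(a\eps/\xi)$. Hence
\begin{equation}\label{dTheta}
|d\Theta|\lesssim a^2\eps\,(1+\eps/\xi^2),
\end{equation}
and in the planar case the $1$ may be replaced by $o(1)$.

Let $\bar\Theta$ be the sum of the two functions $\Theta$, divided by $a^2\eps$. At $\xi=L\eps$ it approximates the defect. By \eqref{dTheta}, its values at $\xi=L\eps$ and at a fixed $\xi=\xi_0$ differ by $O(1/L+\xi_0)$. On compact subsets of $\{\xi>0\}$ it subconverges to a Lipschitz function, which is constant in case (i). The boundary value of that function is the required $\tau$.

In case (ii) we have $\tau=\alpha W$, with $\alpha(y)=8/(8+y)$. So $W$ is continuous. Therefore the harmonic limit $\delta$ of $\xi(\vartheta_u-\vartheta_v)/(a\eps)$ is continuous up to $Y$, with $|\delta|=W$ there. In particular $\xi|\nabla\delta|\to0$ as $\xi\to0$. The planar wing contributes nothing to $\partial_y\bar\Theta$. On the helicoidal wing, $\partial_y\Theta/(a^2\eps)$ has the same limit as
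\[
-\big(\mathsf p_v\,\delta_y+\mathsf q_v\,(\delta_\xi-\delta/\xi)\big)/a .
\]
As $\xi\to0$, the limit of $|\mathsf q_v|/(a\xi)$ tends to $|\alpha'|$. Thus $|(\alpha W)'|\le|\alpha'|W$. Since $\alpha'<0$, this gives $W'\ge0$.
\end{proof}

\subsection*{A Harnack inequality for the scale of the handles}

We identify $y$ with the point $(0,y,0)$.

\begin{proposition}\label{harnack}
There are $\eta_0$ and $C$ with the following property. Let $N$ be $\eta$-crossed in $\BB(0,1)$, with cross $\mathcal K$ of angle $a$, where $\eta\le\eta_0$. Then there is a function $d:[-\frac12,\frac12]\to(0,\eta]$ such that:
\begin{enumerate}[\upshape 1.]
\item Each $q\in N\cap\BB(y,\frac12)$ is within $Ca\,(d(y)+\eta|q-y|)$ of $\mathcal K$.
\item Along any sequence of such surfaces and points with $d(y)\to0$, the models at $y$ at scale $d(y)$ have defect between $1/C$ and $C$.
\item $d(y)\le Cd(y')$ whenever $|y|,|y'|\le\frac14$.
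\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small $\gamma$, and let $r_k=\frac12\gamma^k$ and $\eta_k=2\eta\gamma^{k/2}$. Let $k=k(y)$ be the largest integer such that $N$ is $\eta_j$-crossed in $\BB(y,r_j)$ for all $j\le k$. It is finite because $N$ is smooth. Put $d(y)=\eta_kr_k$. Successive crosses differ by angles $O(a\eta_j)$, which gives statement~1.

If $d(y)\to0$, then $\eta_k\to0$. So Lemma~\ref{conservation}(i) applies in $\BB(y,r_k)$, at a scale comparable to $d(y)$. Suppose that the defect is zero. Then it is zero at all points of $Y$ in $\BB(y,r_k/4)$, so every model there is the cross itself. Hence the wings, divided by $a\,d(y)$, converge to bounded harmonic functions that vanish on $Y$. By the maximum principle, the convergence is uniform up to $Y$. Opposite wings are exchanged by $\rho_Y$, so the linear parts of these functions define a new cross. It follows that $N$ is $C\gamma\eta_k$-crossed in $\BB(y,r_{k+1})$. If $C\gamma<\sqrt\gamma$, this contradicts the choice of $k$.

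So the defect is positive along every such sequence. A diagonal argument gives the uniform bounds in statement~2. By statement~1 and scaling, a model at $y$ at a larger scale $\eps$ has defect at most $C\limsup d(y)/\eps$, provided $\eta\to0$.

Now fix a large constant $B$. Call $(y,\ell)$ {\em bad} if $d(y')\le d(y)/B$ for some $y'$ with $|y'-y|\le\ell$. It suffices to show that, for small $\eta$, there is no bad pair with $|y|\le\frac14$ and $\ell=\frac1{100}$.

Suppose that $(y,\ell)$ is bad and that $d$ exceeds $B^{50}d(y)$ somewhere within $4\ell$ of $y$. Divide the segment from $y$ to that point into forty equal parts. We find a bad pair $(\tilde y,\ell/10)$ with $|\tilde y-y|\le4\ell$ and $d(\tilde y)\ge Bd(y)$. Since $d$ is bounded, this can be repeated only finitely often. We end with a bad pair $(y,\ell)$ such that $d\le B^{50}d(y)$ within $4\ell$ of $y$.

Suppose this happens along a sequence with $\eta\to0$. By statement~1 and the definition of $d$, Lemma~\ref{conservation}(i) applies in the ball about $y$ of radius $\max(4\ell,r_{k(y)})$, at a scale comparable to $d(y)$. So the models at $y$ and $y'$ at scale $d(y)$ have the same defect. But the first defect is at least $1/C$, and the second is at most $C/B$. This is a contradiction if $B>C^2$.
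\end{proof}

Suppose that a sequence $N_n$ is $\eta_0$-crossed in a fixed ball about $p$, with a fixed cross, and that $d_n(p)\to0$. We then say that $N_n$ {\em collapses} at $p$. By statement~3, $d_n\to0$ uniformly near $p$. By statement~1, the limit wings are graphs all the way to $Y$. So by Schwarz reflection the limit near $p$ is a pair of smooth minimal sheets crossing transversely along $Y$. By statement~2, the models at all points of $Y$ near $p$ are Scherk surfaces. By \eqref{uv}, their wings are parallel to the two sheets.

\section{Behavior far from the axis}\label{far}

We use the conformal coordinate $\zeta=s+it$, where $s=\log r$ and $t=\theta-\pi/2$. For a real function $f$ of $\zeta$ we write $f^\dagger=f_s-if_t$. Let
\[
\varphi=\theta-u^+,\qquad V(s)=\varphi|_{\theta=\pi}.
\]
Thus $\varphi$ is the value of $F$ on the upper sheet. It lies between $0$ and $\pi$, and it vanishes for $\theta=0$.

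Near each point of $Y$ with $r$ large, $N_0$ is a flat piece of radius $r/4$. Let $|T|$ be restricted to $|t|\le1$, and put
\[
\nu(s)=e^{-cs}+\int_{s/2}^{2s}e^{-|s-s'|}\,d|T|(s').
\]
Sum statements 1 and 3 of Proposition~\ref{sign} with these exponential weights. The terms $\Lambda$ in statement~3 can then be absorbed. For the flat piece at $s$ we get
\begin{equation}\label{nu}
\Lambda\lesssim\nu(s)\lesssim1/s,\qquad\Ee\lesssim s\,\nu(s).
\end{equation}

For the field $U=(x+iy)\,\Xi(\zeta)$, equation \eqref{TQ} becomes
\begin{equation}\label{virial}
\int(\Xi+\partial\Xi)\,dT=\iint\db\Xi\;\big((u^{+\dagger})^2+(u^{-\dagger})^2\big)\,ds\,dt+O(e^{-cs}).
\end{equation}
We use this only when $\Xi$ is real on $t=0$ and $\db\Xi$ vanishes there to high order.

We call errors $O(e^{-cs})$ {\em negligible}. The strip $|t|\le e^{-s/2}$ makes a negligible contribution to the right side of \eqref{virial}, and the mass of $T$ outside that strip is negligible. By Proposition~\ref{sheets}, $|\Delta_\zeta u^\pm|\lesssim e^{-2s}(1+t^{-4})$. So, up to negligible errors, we may treat $u^\pm$ as harmonic on each side of $t=0$. By \eqref{mean}, we may treat $m$ as harmonic across $t=0$. In pointwise estimates these errors have size $e^{-cs}|t|^{-C}$, which is harmless against $\db\Xi$.

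\subsection*{The two sheets at a large radius}

\begin{lemma}\label{liouville}
Let $s_i\to\infty$, and take any $Y$-helicoids. After passing to a subsequence, the functions $\varphi(s_i+s,\theta)$ converge, for $\theta\ne\pi/2$, to
\[
V_0\min(1,2\theta/\pi)
\]
for a constant $V_0\in[0,\pi/2]$. Consequently $w$ converges to $\pi-2V_0+(2V_0/\pi)|t|$.
\end{lemma}

\begin{proof}
Within bounded distance of $Y$, the surfaces subconverge to two horizontal planes $z=\pm h$. So $u^+\ge-o(1)$ on $|x|=K$. By the maximum principle, $u^+\ge-o(1)-C|t|$. Hence the bounded harmonic limit of $\varphi$ is at most $\pi/2$. Moreover, for $|t|\le1$ and $|x|\ge K$, we have $F\le\pi/2+o(1)$ on the upper sheet and $F\ge\pi/2-o(1)$ on the lower one.

Let $f$ be a smooth concave function with $f(F)=F$ for $F\le c_1$, and $f$ constant for $F\ge c_2$, where $c_1<c_2<\pi/2$. Then $f(F)$ is constant on the lower sheet. Also $\Delta_MF=O(|\nabla z|^2/r^2)$. Therefore, for smooth $\psi$ supported in a unit box in $|t|<1$,
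\begin{equation}\label{kappa}
\iint f(\varphi)\,\Delta\psi=-\int\psi\,d\kappa+O(e^{-cs}),\qquad d\kappa=|f''(F)|\,|\nabla F|^2\,dA .
\end{equation}

Letting $c_1\to\pi/2$, we see that the limit of $\varphi$ is superharmonic in the half-plane $\theta>0$. Being bounded and zero on the boundary, it is the Green potential of a measure $\kappa_\infty\ge0$ on the line $t=0$. If $\kappa_\infty=0$, we are done. Otherwise its restriction to that line is
\[
\frac1{4\pi}\int\log\Big(1+\frac{\pi^2}{(s-s')^2}\Big)\,d\kappa_\infty(s'),
\]
which is strictly convex off the support of $\kappa_\infty$.

By Lemma~\ref{flatlimit}, $h=(w^\dagger)^2$ is holomorphic, and it is real on the line. Along the line $w_s^2=\max(h,0)$, and $\kappa_\infty$ vanishes where $h>0$. So on a maximal interval where $h>0$, the limit of $\varphi$ would be strictly convex and bounded, with derivative zero at each finite endpoint. No such interval exists. Hence the limit is constant on the line, and the formula follows.
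\end{proof}

\subsection*{Sparse handles stay near the axis}

\begin{proposition}\label{sparse}
There is an $\eta>0$ with the following property. If $V(s)\le\eta$ for all $s\ge s_*$, then all nodes lie in a ball whose radius depends only on $s_*$.
\end{proposition}

\begin{proof}
Use \eqref{kappa} with $c_1=\frac12$, $c_2=1$ and $f''<0$ between them. For large $\sigma$, let
\[
B(\sigma)=(\kappa+\sigma|T|)\big(\{\sigma\le s\le2\sigma,\ |t|\le1\}\big),\qquad B^*(\sigma)=\max_{|j|\le4}B(2^j\sigma).
\]
We will show that, for large $\sigma$,
\begin{equation}\label{iterate}
B(\sigma)\le(C\eta+o(1))\,B^*(\sigma)+Ce^{-c\sigma}.
\end{equation}

By Lemma~\ref{liouville}, $f(\varphi)=\varphi$ for $\frac14\le|t|\le1$, and $\kappa$ has mass $O(\eta)$ per unit length in $s$. Consider the function equal to $f(\varphi)$ for $|t|\le1$ and to $\varphi$ elsewhere, on the rectangle $\sigma/8\le s\le16\sigma$, $0\le\theta\le16\sigma$. By \eqref{kappa}, up to a negligible error it is the sum of the Green potential of $\kappa$ and a bounded harmonic function $\varphi_0$ vanishing on $\theta=0$. Away from the other three sides, $|\nabla^k\varphi_0|\lesssim\sigma^{-k}$. Put
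\[
\varphi_1=\varphi-\varphi_0,\qquad\hat\kappa(s)=\int_{\sigma/8}^{16\sigma}(1+|s-s'|)^{-3/2}\,d\kappa(s').
\]
Then $\int\hat\kappa\lesssim B^*$ and $\int\hat\kappa^2\lesssim\eta B^*$.

On unit boxes along $t=0$, the Green potential has $L^2$ norm $O(\hat\kappa)$. So the set where $\varphi\ge\frac12$ has area $O(\hat\kappa^2)$ in such a box, and $\varphi_1$ has $L^1$ norm $O(\hat\kappa)$ there. Since $|\nabla F|\le|\nabla z|+1/r$, it follows from \eqref{nu} that
\begin{equation}\label{kappabound}
\kappa([s,s+1])\lesssim s\,\nu(s)+\hat\kappa(s)^2 .
\end{equation}
Interior estimates give $|\nabla\varphi_1|\lesssim\hat\kappa\,|t|^{-3}$ for $\theta\le\pi$. For $\theta\ge\pi$ they give $|\nabla\varphi_1|\lesssim\int(\theta^2+|s-s'|^2)^{-1}d\kappa(s')$.

Let $\chi(s)\ge0$ be a bump function at scale $\sigma$, equal to $1$ on $[\sigma/2,5\sigma]$. Let $\Xi$ be a high-order Taylor polynomial of $\chi(s+it)$ in $t$. Cut off its nonconstant terms in $\frac12\le|t|\le1$, and cut off the whole function at $|t|\approx\sigma$. Then
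\[
|\db\Xi|\lesssim\sigma^{-1}\min(1,|t|^k),
\]
with $k$ as large as we wish. The corresponding vector field is tangent to $X$, so the real part of \eqref{virial} holds on $D$.

We have $(u^{+\dagger})^2=-1+2i\varphi^\dagger+(\varphi^\dagger)^2$, and similarly for the lower sheet. The constant and linear terms are holomorphic on each sheet, and they are real on $X$. Their sum is holomorphic across $t=0$, because $m$ is harmonic. By Stokes' theorem they contribute nothing. Neither does $(\varphi_0^\dagger)^2$. By the estimates above and Minkowski's inequality, the term $(\varphi_1^\dagger)^2$ contributes $O(\sigma^{-1}\int\hat\kappa^2)$.

For the cross term, let $G=\Xi\varphi_0^\dagger$, and let $\beta(t)$ be a cutoff function equal to $1$ for $|t|\le\frac12$ and to $0$ for $|t|\ge1$. By Stokes' theorem,
\[
\Re\iint\db G\,\varphi_1^\dagger=\Re\iint\big(\beta\,\db G+\tfrac i2\beta'G\big)\varphi_1^\dagger .
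\]
Here $|\db G|\lesssim\sigma^{-2}|t|^k$. Also $iG=\omega(s)+O(\sigma^{-2})$, where $\omega=\chi\,\partial_\theta\varphi_0|_{\theta=0}$ is real and $\omega'=O(\sigma^{-2})$. After an integration by parts in $s$, the cross term is $O(\sigma^{-2}\int\hat\kappa)$.

Altogether,
\[
\sigma\Big|\int(\chi+\chi')\,dT\Big|\le(C\eta+o(1))B^*+Ce^{-c\sigma}.
\]
By Proposition~\ref{sign}(2) and \eqref{nu}, the same bound holds for $\sigma\int\chi\,d|T|$. Together with \eqref{kappabound}, this proves \eqref{iterate}.

Now $B(\sigma)\lesssim\sigma$. Multiply \eqref{iterate} by $\sigma^2/(1+(\sigma/L)^4)$, take the supremum over large $\sigma$, and let $L\to\infty$. If $\eta$ is small, we get
\begin{equation}\label{decay}
B(\sigma)\le C(s_*)\,\sigma^{-2}.
\end{equation}

Suppose there is a node at $s=\sigma$. If $\Lambda\ge c\sigma^{-2}$ for the flat piece there, then $B^*(\sigma)\ge c/\sigma$ by \eqref{nu}. Otherwise Proposition~\ref{sign}(4) gives $F>1$ within distance $cr^{1/8}$ of the node. On the upper sheet, in a sector of directions transverse to $Y$, we have $F<\frac12$ at distance comparable to $r$. The length-area inequality in that sector gives $\kappa([\sigma-1,\sigma+1])\ge c/\sigma$. In both cases \eqref{decay} bounds $\sigma$.
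\end{proof}

\subsection*{Dense handles collapse}

Let $w_*(s)>0$ be the value of $w$ at $t=e^{-s/2}$.

\begin{lemma}\label{law}
Suppose that $V(s_1)\ge\eta/2$, and let $\psi$ be supported in $[s_1-1,s_1+1]$, with bounded derivatives. Then, as $s_1\to\infty$,
\[
\int\psi'\,w_*\,ds=\int\frac{\pi}{2V}\,(\psi+\psi')\,dT+o(\nu(s_1))+O(e^{-cs_1}).
\]
\end{lemma}

\begin{proof}
The expression in parentheses on the right of \eqref{virial} is $\frac12(m^\dagger)^2+\frac12(w^\dagger)^2$, and $m^\dagger$ is holomorphic. Solving \eqref{TQ} with the Cauchy kernel gives
\[
(w^\dagger)^2=h+O(\nu\,|t|^{-C}),
\]
where $h$ is holomorphic, and real on $t=0$. By Lemma~\ref{liouville}, $h=-A^2$ for a holomorphic function $A=2V(s_1)/\pi+o(1)$. Taking square roots, and using $|\nabla w|\lesssim1/t$ for very small $t$, we get $|w^\dagger+iA|\lesssim\nu\,t^{-C}$ for $t>0$. Hence
\[
(w^\dagger)^2=A^2-2iAw^\dagger+O(\nu^2t^{-C}).
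\]

Let $\Psi$ be a high-order Taylor polynomial of $\psi(s+it)$ in $t$, cut off in $t$. Apply \eqref{virial} with $\Xi=\Psi/A$. The left side is the integral against $T$ in the statement, up to the stated errors. On the right side the holomorphic terms drop out. Up to $O(\nu^2)$ and negligible errors, what remains is
\[
2\Re\iint_{t>0}\db\Psi\,(-iw^\dagger)=-\iint_{t>0}w\,\Delta(\Im\Psi)=\int\psi'\,w_*\,ds .
\]
The last step is Green's formula, applied after shifting $\Im\Psi$ so that it vanishes on the curve $t=e^{-s/2}$.
\end{proof}

\begin{theorem}\label{dichotomy}
Let $M_n$ be a sequence of $Y$-helicoids. After passing to a subsequence, either all the nodes lie in a fixed ball, or the surfaces $N_0\subset M_n$ collapse at $(0,y,0)$ for every sufficiently large $y$.
\end{theorem}

\begin{proof}
By Proposition~\ref{sparse}, we may assume that $V(s_n)\ge\eta$ on $M_n$, where $s_n\to\infty$.

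\smallskip
Claim 1: For large $a$, $\displaystyle\limsup_{n\to\infty}\int_{a-1}^{a}w_*\,ds\lesssim e^{-ca}$.

\begin{proof}[Proof of Claim 1]
Suppose that $V\ge\eta/2$ on $[a,b]$. Sum Lemma~\ref{law} over a partition of unity, for a function $\psi$ that equals $1$ on $[a+1,b-1]$ and vanishes outside $[a,b]$. By Lemma~\ref{liouville} and Green's formula, smooth unit-scale averages of $w_*$ equal $\pi-2V+o(1)$. So Proposition~\ref{sign}(2) and \eqref{nu} give
\begin{equation}\label{monotone}
V(a)-V(b)\ge c\int_a^b\nu\,ds-o(1)\qquad(a\to\infty).
\end{equation}
By continuity, $V\ge\eta/2$ on $[s_0,s_n]$ for a fixed $s_0$. Moreover $\int_{s_0}^{s_n}\nu\lesssim1$.

Suppose that $\eta/2\le V(s)\le\pi/2-\delta$, with $s$ large. Use \eqref{kappa} with $c_1=\pi/2-\delta/2$. By Lemma~\ref{liouville}, the mass of $\kappa$ in a unit box about $s$ is bounded below, while the area of its support in the $\zeta$-plane is $o(1)$. So $\Ee\ge c_\delta$, and \eqref{nu} gives $\nu(s)\ge c_\delta/s$. Since $\int ds/s$ diverges, there are $b_n\in[\sqrt{s_n},s_n]$ with $V(b_n)\to\pi/2$.

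Sum Lemma~\ref{law} again. This time let $\psi=e^{(s-a)/2}$ on $[a/2,a]$, let $\psi$ be nondecreasing up to $b_n-1$ and constant on $[a+1,b_n-1]$, and cut it off at unit scale at both ends. Except near the ends, the errors $o(\nu)$ are absorbed by the negative integral against $T$. The inner end contributes $O(e^{-ca})$. The outer end contributes $o(1)$ as $n\to\infty$. Since $w_*>0$, the claim follows.
\end{proof}

In the rest of the proof, $y$ is large and $n$ is large depending on $y$. By Claim~1 and Lemma~\ref{liouville}, $V=\pi/2-o(1)$. So near $(0,y,0)$, at scale $y$, the surface $N_0$ is within vertical distance $o(1)$ of $\hat H\cup P$. Thus Proposition~\ref{harnack} applies in a ball of radius $cy$, with angle about $1/y$. Each fixed step in the definition of $d$ eventually succeeds, so $d(y)=o(y)$ in the original units.

Let $W_n(y)$ be the largest $b\le c$ such that
\[
\max\{|z|:(x,y',z)\in N_0,\ |x|\le by,\ |y'-y|\le by\}\ge2b .
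\]
For the model \eqref{flatmodel}, in the original units, this maximum is $W+b$. So by statements 1 and 2 of Proposition~\ref{harnack}, $W_n(y)$ is comparable to $d(y)/y$, and it equals the offset of the model up to a factor $1+o(1)$.

\smallskip
Claim 2: $W_n(9y/8)\ge(1-o(1))\,W_n(y)$ as $y\to\infty$.

\begin{proof}[Proof of Claim 2]
By statement~3 of Proposition~\ref{harnack}, the values of $d$ on $[y/2,3y/2]$ are comparable. By statement~1, the hypotheses of Lemma~\ref{conservation}(ii) hold at a scale comparable to $d(y)$. The claim is the conclusion of that lemma.
\end{proof}

Write $W=W_n(y)$. At $t=\eps W$, with $\eps$ small and fixed, the model shows that $w\ge W$. If $\eps W\ge2e^{-s/2}$, the Poisson formula gives
\[
W\le\frac C{\eps W}\int_{s-1}^{s+1}w_*+C\eps W+Ce^{-cs}.
\]
So in any case Claim~1 gives $\limsup_nW_n(y)\lesssim y^{-c}$.

On the other hand, Claim~2 gives $W_n(y_0)\le(y/y_0)^{c/2}\,W_n(y)$, if $y_0$ is large, $y=(9/8)^ky_0$, and $n$ is large depending on $k$. Let $n\to\infty$ and then $k\to\infty$. We conclude that $W_n(y_0)\to0$, so $d_n(y_0)\to0$.
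\end{proof}

\section{The limit as the genus tends to infinity}\label{limit}

Let $M_n$ be as in Theorem~\ref{main}. It suffices to prove the theorem for a subsequence of an arbitrary subsequence. So we may assume that the $M_n$ converge to a varifold $M_\infty$, smoothly away from $Y$. We may also assume that, for each rational interval of $Y$, the number of nodes in it is either bounded or tends to infinity. Let $\mathcal A\subset Y$ be the closed set of points all of whose neighborhoods contain unboundedly many nodes.

\begin{lemma}\label{multone}
Every component of $M_\infty\setminus Y$ contains points with $r$ arbitrarily large, and has multiplicity one.
\end{lemma}

\begin{proof}
Suppose that $r$ is bounded on a component. By \eqref{barrier}, so is $z$. Its boundary lies in $Y$, so the maximum principle gives $x=z=0$ on it, which is absurd. For large $r$, the two sheets of Proposition~\ref{sheets} have distinct limits, by Lemma~\ref{liouville}.
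\end{proof}

\subsection*{Collapse spreads along the line}

\begin{proposition}\label{open}
Let $p\in\mathcal A$. After passing to a subsequence, there are components $N_n$ of $M_n$ in a neighborhood of $p$ that collapse at $p$. In particular, $\mathcal A$ is open in $Y$.
\end{proposition}

\begin{proof}
Choose a small solid cylinder about $Y$, centered at $p$, in which $M_\infty$ is close to a tangent cone. By the area bounds, only boundedly many components of $M_n$ in this cylinder come near $p$. So we may choose components $N_n$ that have unboundedly many nodes in every neighborhood of $p$. Let $N_\infty$ be their limit.

\smallskip
Claim 1: Every tangent cone of $N_\infty$ at $p$ is a cross, or a plane of multiplicity two containing $Y$.

\begin{proof}[Proof of Claim 1]
Recall \eqref{cones}. Suppose the cone is perpendicular to $Y$. Then the boundary curves in the cylinder are graphs over a circle, and each is $\rho_Y$-invariant. By Lemma~\ref{disks}, each component has just one boundary curve. By Rad\'o's theorem it is a graph, so it has only one node. This is a contradiction.

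So the cone consists of half-planes. If $p\ne0$, we may assume that $y>0$ at $p$. By Lemma~\ref{slices}, $N_n/\rho_Y$ is the product of a level arc of $y$ with an interval. So $N_n$ has exactly four wings. If $p=0$, each wing must cross $H$, and again there are exactly four, since $M_n\cap H=X\cup Z$.

By \eqref{tube}, the area ratio of $N_n$ is close to $2$. So a tangent cone of $N_\infty$ has at most four half-planes. The same argument in smaller cylinders shows that it has at least four. Since it is $\rho_Y$-invariant, the claim follows.
\end{proof}

Let $h(r)$ be the least $h$ such that $N_\infty\cap\BB(p,r)$ lies within distance $h$ of a plane containing $Y$. By Lemma~\ref{multone}, $h(r)>0$. Below we apply Lemma~\ref{flatlimit} to dilations of $N_\infty$. This is legitimate, by approximation with the $N_n$.

\smallskip
Claim 2: There are $r_k\to0$ and $\eta_k\to0$ such that $N_\infty$ is $\eta_k$-crossed in $\BB(p,r_k)$.

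\begin{proof}[Proof of Claim 2]
This is clear if some tangent cone is a cross. So assume that $\bar h(r)=\sup_{r'\le r}h(r')/r'$ tends to $0$.

Suppose first that $h(r)\lesssim r^{1+c}$ for some $c>0$. Take $p$ as origin, and take the tangent plane to be horizontal. Over the domain $x>|y|^{1+c/2}$, near the origin, $N_\infty$ consists of two disjoint graphs. By (b), their difference satisfies a uniformly elliptic equation with first-order coefficients $O(x^{-1+c'})$, for some $c'>0$. The boundary of the domain has H\"older continuous tangent. So Hopf's boundary lemma shows that the difference is at least $cx$ along the $x$-axis. This contradicts $\bar h\to0$.

So $\bar h$ has no power decay. Hence for each $k$ there are arbitrarily small $r$ with $\bar h(kr)\le2\bar h(r)$. Choose $r_k\le r$ attaining $\bar h(r)$. Then $h(Rr_k)\le2R\,h(r_k)$ for all $R\le k$.

Rescale by $r_k$ horizontally and by $h(r_k)$ vertically. By Lemma~\ref{flatlimit}, the limit has $w=\alpha|x|$. Its $m$ is harmonic and grows at most like $R\log R$, so $m$ is linear. By the definition of $h$, we have $\alpha>0$. This proves the claim.
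\end{proof}

Apply Proposition~\ref{harnack} to $N_n$ in $\BB(p,r_k)$. After passing to a subsequence, let $d_k$ be the limit of $d(p)$ as $n\to\infty$, in the original units. If $d_k=0$ for some $k$, we are done.

Otherwise $N_\infty$ has a model with positive defect at the scales $d_k$. This model is not a Scherk surface, because all area ratios of $N_\infty$ about $p$ are at least two. So it is \eqref{flatmodel} with $W>0$. Let $r'_k\le d_k$ maximize $h(r)/\sqrt r$. Since $W>0$, we have $r_k'/d_k\to0$. Also
\[
h(Rr'_k)\le\sqrt R\;h(r_k')\qquad\text{for }0<R\le d_k/r_k'.
\]
So the tangent cone along the $r'_k$ is not a cross, and $h(r_k')/r_k'\to0$. Lemma~\ref{flatlimit} now gives a limit with $w=0$ and $m$ linear. That contradicts the definition of $h$.

Finally, near a point of collapse the models are Scherk surfaces, so all nearby points of $Y$ lie in $\mathcal A$.
\end{proof}

\subsection*{Identification of the limit}

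\begin{proof}[Proof of Theorem~\ref{main}]
Suppose all the nodes stayed in a fixed ball. Then $\mathcal A$ would be nonempty, compact and open in $Y$, which is impossible. So the second alternative of Theorem~\ref{dichotomy} holds, and $\mathcal A=Y$.

\smallskip
Claim 1: Near each point of $Y$, $M_\infty$ consists of exactly two smooth sheets crossing transversely along $Y$.

\begin{proof}[Proof of Claim 1]
This holds for large $y$, by Theorem~\ref{dichotomy}. Suppose it holds on the open ray $(y_*,\infty)$. By Proposition~\ref{open}, some components $N_n$ collapse at $y_*$. We must show that no other components approach $y_*$.

Such components would have no nodes in compact subsets of the ray, for large $n$. The tangent cone of their limit at $y_*$ would consist of half-planes. By (a), at a small scale $b$ near the point $y_*+b$, they would contain a smooth graph close to a plane through $Y$. But $N_n$ is connected there and has wings on both sides of that plane. This contradicts embeddedness.
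\end{proof}

Thus $M_\infty$ is a properly immersed minimal surface whose only self-intersection is the double line $Y$. At the origin one sheet contains $X$ and the other contains $Z$. Let $S_1$ and $S_2$ be the connected immersed surfaces obtained by continuing these two sheets.

\smallskip
Claim 2: $S_1$ and $S_2$ are distinct, embedded and simply connected.

\begin{proof}[Proof of Claim 2]
Suppose that a path in $M_\infty\setminus Y$ joins the two sheets. Close it up in $M_n/\rho_Y$ with a short level arc of $y$ that crosses the row of handles. This gives Jordan curves in a fixed compact set. The disks they bound also lie in a fixed compact set, by the convex hull property. But the two halves of the row lie on opposite sides of such a curve, and both extend arbitrarily far as $n\to\infty$. This is a contradiction. So $S_1\ne S_2$, and both are embedded.

Similarly, a Jordan curve in $(M_\infty\setminus Y)/\rho_Y$ gives a curve in $M_n/\rho_Y$ that is disjoint from the row. The disk it bounds cannot meet the row, so it stays away from $Y$ and passes to the limit. Hence each component of $(M_\infty\setminus Y)/\rho_Y$ is simply connected. So each $S_j$ is the union of two disks glued along $Y$.
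\end{proof}

For large $r$, the surface $S_1$ consists of the limit of $u^+$ over $0\le\theta\le\pi/2$, together with its reflections in $X$ and $Y$. So $z$ is bounded there. By \eqref{barrier}, $z$ is bounded on all of $S_1$. By the half-space theorem \cite{HM}, $S_1$ is a plane, and so $S_1=P$.

Meeks and Rosenberg \cite{MR} proved that a properly embedded, simply connected minimal surface is a plane or a helicoid. The surface $S_2$ contains $Y\cup Z$. It also contains the limit of $u^+$ over $\theta>\pi/2$, on which $\theta-z$ is bounded. Hence $S_2=\hat H$.

These two surfaces account for all the sheets at large $r$. By Lemma~\ref{multone}, $M_\infty=\hat H\cup P$ with multiplicity one. This proves statement~1. Statement~2 follows because the $M_n$ collapse at every point of $Y$; see the end of Section~\ref{cross}.
\end{proof}

\end{document}
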